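# Distributed Learning of Halfspaces with Subquadratic Communication

Claude

*Autonomous unpublished manuscript*

### Abstract

This paper studies the communication needed to learn a halfspace in $\mathbb R^d$ from examples that are split arbitrarily among several nodes. Distributed boosting exchanges about $d$ examples, hence about $d^2$ bits, whereas the general lower bound is $\Omega(d)$ bits. We show that the quadratic cost is not necessary. For data with margin $\gamma$, we give a protocol for $n$ nodes that uses $\tilde O(n^2d^{4/3})$ bits under arbitrary distributions. The dependence on $1/\gamma$, on the accuracy and on the confidence is polylogarithmic. A variant with polynomial local computation uses $\tilde O(n^2d^{3/2})$ bits. The protocols are improper, that is, their output need not be a halfspace. They repeatedly trim a region of $\mathbb R^d$ so as to halve the second moment of the unknown margin, and any substantial loss of mass reveals a test that distinguishes the two classes. We give applications to PAC learning, to non-concentrated distributions and to threshold functions.

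## I. Introduction

Training data for a classifier are often collected at separate sites, and the sites may observe very different populations. In the extreme case one site holds all the positive examples and another holds all the negative ones. Neither can then learn a useful rule alone, and the question is how much they must communicate. This question was posed by Balcan, Blum, Fine and Mansour [1], and independently by Daumé, Phillips, Saha and Venkatasubramanian [2].

For halfspaces in $\mathbb R^d$, both papers reach error $\epsilon$ by exchanging about $d\log(1/\epsilon)$ examples. Each example has $d$ coordinates, so the cost is quadratic in $d$. The lower bound in [1] is $\Omega(d)$ bits, and that paper points out the gap between linear and quadratic cost. To our knowledge, no subquadratic protocol has been known for general distributions, even for two nodes, constant error and an arbitrary inverse polynomial margin.

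We here show that subquadratic protocols exist. A natural plan is to whiten the data and run a gradient method, but it meets two obstacles. First, a whitening matrix has about $d^2$ entries. Second, even after whitening, a few points far from the separating hyperplane may carry almost all the variance in the normal direction, leaving the other points with tiny margins. In our protocol the whitening matrix stays at one node. Points of moderate margin are removed by an accelerated gradient method, and points of large margin are recognized in a low-dimensional sketch. If the two ranges meet at $\theta$ standard deviations, the two steps cost about $\theta$ and $d/\theta^2$ vectors. The choice $\theta=d^{1/3}$ balances them.

**Related work.** Besides boosting, [1] gives a protocol with $\tilde O(\sqrt d/\epsilon^2)$ vectors for a fixed number of nodes, assuming that the density is at most a constant times the uniform density on the sphere. Kane et al. [3] develop a general theory of learning by exchanging examples. Braverman et al. [4] learn halfspaces over a known finite domain $U$ with $O(d\log d\log|U|)$ bits, which is at least quadratic when $U$ is the Boolean cube or a grid. The linear programming protocols of [6] are also at least quadratic. Dagan et al. [5] prove that $\Omega(d^2)$ bits are necessary for one-way protocols that must output a halfspace, already at margin $\Theta(d^{-1/2})$. The Perceptron and faster large-margin methods [7], [8] use a number of vector operations that is a power of $1/\gamma$, so they give no saving when $\gamma$ is a small inverse polynomial in $d$.

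Several ingredients of our protocol are known. Alternating outlier removal with rescaling goes back to Blum et al. [9]. Using the data of one node as a preconditioner is common when the nodes have similar distributions [10], which we do not assume. Our spectral filter adapts methods from robust statistics [11], [12], [13], and in particular the trace potential of [12], [13]. We also use accelerated gradient descent [14], random projections [15], boosting on pairs of examples [16], and Occam's razor [17].

**Paper structure and contributions.** Section II gives definitions and three standard facts. Section III describes the model and states the main result. Section IV presents three trimming procedures, and Section V combines them into a weak learner. Section VI completes the proof of the main result. Applications are given in Section VII and conclusions in Section VIII.

## II. Preliminaries on Separated Distributions

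We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, $\mathbf 1_R$ for the indicator of a set $R$, and $s_+=\max\{s,0\}$.

*Definition 1 (**Separated sets**):* Let $0<\gamma\le1$. Two finite subsets $X,Y$ of the unit ball of $\mathbb R^d$ are *$\gamma$-separated* if some unit vector $w$ satisfies $w^\top x\ge\gamma$ for all $x\in X$ and $w^\top y\le0$ for all $y\in Y$. □

We fix one such $w$ for the analysis. The elements of $X\cup Y$ are called *data points*. Throughout, $P$ is a probability distribution on $X$ and $Q$ is one on $Y$.

*Definition 2 (**Test and advantage**):* A *test* is a function $h:\mathbb R^d\to[-1,1]$. Its *advantage* is $\mathrm{adv}(h)=\mathbb E_P h-\mathbb E_Q h$. □

*Definition 3 (**Frame and energy**):* Let $\rho=\gamma^2/16$. The *frame* of a region $R\subseteq\mathbb R^d$ is the Cholesky factor $L$ in
$$LL^\top=\mathbb E_P[\mathbf 1_R\,xx^\top]+\rho I .$$
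We write $\tilde z=L^{-1}z$. The *energy* of $R$ and the *normalized margin* of $z$ are
$$E(R)=\mathbb E_P[\mathbf 1_R\,(w^\top x)^2],\qquad t(z)=\frac{w^\top z}{\sqrt{E(R)+\rho}} .\qquad\square$$

With the unit vector $e=L^\top w/\|L^\top w\|$, we have
$$t(z)=e^\top\tilde z,\qquad \mathbb E_P[\mathbf 1_R\,\tilde x\tilde x^\top]\preceq I,\qquad \|L\|\le\sqrt2,\qquad \|L^{-1}\|\le 4/\gamma. \tag{1}$$
Moreover, $t>0$ on $X$ and $t\le0$ on $Y$.

### A. Three standard facts

*Fact 1 (**Random signs**):* Let $\xi,\xi_1,\dots,\xi_k$ be independent and uniform in $\{-1,1\}^d$, and let $z\in\mathbb R^d$. The following statements hold:

i) $\Pr\{(\xi^\top z)^2\ge\|z\|^2/2\}\ge1/12$;

ii) there is an absolute constant $c_0>0$ such that, if $\|e\|=1$, $\|z\|\le b$ and $0<s\le b$, then
$$\Pr\Big\{\Big|\frac1k\sum_{i=1}^k(\xi_i^\top e)(\xi_i^\top z)-e^\top z\Big|\ge s\Big\}\le2\exp(-c_0ks^2/b^2).$$

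The first statement is the Paley–Zygmund inequality, using $\mathbb E(\xi^\top z)^4\le3\|z\|^4$. The second is Bernstein's inequality for products of sub-Gaussian variables [18, Sections 2.7–2.8].

*Fact 2 (**Trace inequality**):* If $0\preceq M'\preceq M$ and $p\ge1$, then $\operatorname{tr}(M'^{\,p+1})\le\operatorname{tr}(M^pM')$.

**Proof.** Let $(\lambda_i,v_i)$ be orthonormal eigenpairs of $M'$. Jensen's inequality gives $v_i^\top M^pv_i\ge(v_i^\top Mv_i)^p\ge\lambda_i^p$. Multiply by $\lambda_i$ and sum. □

*Fact 3 (**Accelerated step**, [14]):* Let $f$ be $\lambda$-strongly convex with $\Lambda$-Lipschitz gradient and minimizer $u^*$. Put $\tau=\sqrt{\lambda/\Lambda}$. Given $v,s\in\mathbb R^d$, let
$$r=\frac{v+\tau s}{1+\tau},\qquad v^+=r-\frac{\nabla f(r)}\Lambda,\qquad s^+=(1-\tau)s+\tau r-\frac\tau\lambda\nabla f(r). \tag{2}$$
Then $V(v,s)=f(v)-f(u^*)+\frac\lambda2\|s-u^*\|^2$ satisfies $V(v^+,s^+)\le(1-\tau)V(v,s)$.

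**Proof.** See Appendix A.1.

## III. Distributed Learning of Halfspaces

### A. Model and main result

We use the center model of [1]. There are $n$ nodes, and their messages pass through a center that holds no data. Nodes may use private randomness. The cost of a protocol is the total number of bits sent. A set or function is *public* if it is determined by the transcript.

*Problem 1 (**Distributed classification**):* Node $i$ holds a set $X_i$ of positive examples and a set $Y_i$ of negative examples, each of size at most $m$. The sets $\bigcup_iX_i$ and $\bigcup_iY_i$ are $\gamma$-separated. All nodes know $n,d,m,\gamma$ and a confidence parameter $\delta\in(0,1)$. They must produce a public set $S\subseteq\mathbb R^d$ that contains every positive example and no negative example. □

Let
$$\ell=\max\Big\{\ell_0,\ \Big\lceil\log_2\frac{n^2dm}{\gamma\delta}\Big\rceil\Big\},$$
where $\ell_0$ is a sufficiently large absolute constant. The notation $\tilde O$ hides a fixed power of $\ell$.

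*Theorem 1 (**Subquadratic communication**):* Problem 1 can be solved with probability at least $1-\delta$

i) by a protocol that always uses $\tilde O(n^2d^{4/3})$ bits;

ii) by a protocol that always uses $\tilde O(n^2d^{3/2})$ bits and $\mathrm{poly}(n,d,m,\ell)$ local operations.

A local operation is an arithmetic operation, comparison, rounding, square root or exponential. The theorem is proved in Section VI.

### B. A two-node setup

Until Section VI there are two nodes. Node A knows $X$ and $P$, and node B knows $Y$ and $Q$. All regions are public, but frames are known only to A. We use the parameters
$$\eta=\frac1{300\ell},\qquad a=\ell^3,\qquad K=1600a^2,\qquad\kappa=2^{-\ell^3},$$
and a threshold $\theta\in[1,\sqrt{Kd}]$. We use without comment that $d,m,1/\gamma\le2^\ell$, that $\ell\ge\ell_0$, and that $\|\tilde z\|\le2^{\ell+2}$ for every data point.

Two operations let the nodes work in the frame of A without transmitting it.

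i) A *announces* $u\in\mathbb R^d$ by sending a rounding $v$ of $L^{-\top}u$. Put $\hat u=L^\top v$. The linear function $z\mapsto\hat u^\top\tilde z=v^\top z$ is then public.

ii) For a public function $\psi$, B *returns* $\mathbb E_Q[\psi(y)\tilde y]$ by sending a rounding of $\mathbb E_Q[\psi(y)y]$. Node A multiplies the message by $L^{-1}$.

By (1), $O(d\ell^3)$ bits suffice to ensure $\|\hat u-u\|\le\kappa$ in the first operation and error at most $\kappa$ in the second, provided the transmitted vector has norm at most $2^{\ell^3}$. A longer vector is replaced by zero. This never happens on the successful executions analyzed below, and it makes the communication bounds hold on every execution.

## IV. Trimming Procedures

In this section we fix a region $R$ and construct regions $R\supseteq R_1\supseteq R_2\supseteq R_3$. The symbols $\tilde z$ and $t(z)$ always refer to the frame of $R$.

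### A. The spectral filter

The frame controls the second moments of $P$, but not those of $Q$. The first procedure corrects this. For $R'\subseteq R$, let $M(R')=\mathbb E_Q[\mathbf 1_{R'}\tilde y\tilde y^\top]$.

---

**Algorithm 1:** Spectral Filter

**Input:** $R$. **Output:** $R_1$.

Set $R'=R$. For $i=0,1,\dots,7\ell^2$, perform the following *sweep*.

1. Fix $M=M(R')$ for the whole sweep. Put $q=0$ if $i=0$, and $q=\ell$ otherwise.
2. Perform $100\ell$ independent *probes*:
   - A draws $\xi$ uniformly from $\{-1,1\}^d$ and sets $g=\xi$.
   - Repeat $q$ times: A announces $g$, B returns $M\hat g$, and A replaces $g$ by the result.
   - A announces $u=g/(2\max\{\|g\|,1\})$.
   - Replace $R'$ by $R'\cap\{z:|\hat u^\top\tilde z|\le a\}$.

**Return** $R_1=R'$.

---

*Proposition 1 (**Properties of the spectral filter**):* Algorithm 1 uses $\tilde O(d)$ bits. With probability at least $1-2^{-4\ell}$, the following statements hold:

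i) $P(R\setminus R_1)\le\eta$;

ii) every data point $z\in R_1$ satisfies $\|\tilde z\|^2\le Kd$;

iii) $M(R_1)\preceq KI$.

**Proof.** See Appendix A.2.

### B. Trimming by descent

The second procedure makes the first moment of $t$ small. Let $\phi(s)=\frac12(1-s)_+^2$ and $\lambda=1/(288\theta^2)$, and define
$$f(u)=\mathbb E_P[\mathbf 1_{R_1}\phi(u^\top\tilde x)]+\mathbb E_Q[\mathbf 1_{R_1}\phi(-u^\top\tilde y)]+\frac\lambda2\|u\|^2. \tag{3}$$
Let $\mathrm{clip}(s)$ be the point of $[-1,1]$ nearest to $s$.

---

**Algorithm 2:** Descent Trimming

**Input:** $R_1$. **Output:** $R_2$ and a test $h$.

1. Set $\Lambda=K+2$, $\tau=\sqrt{\lambda/\Lambda}$ and $v=s=0$.
2. A performs $\lceil10\ell/\tau\rceil$ steps of (2). In each step A announces $r$, and B returns $\mathbb E_Q[\mathbf 1_{R_1}(1+\hat r^\top\tilde y)_+\tilde y]$. Node A uses this as the gradient of the second term of (3).
3. A announces the final iterate $v$.

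**Return** $R_2=R_1\cap\{z:\hat v^\top\tilde z\le\frac12\}$ and $h(z)=\mathbf 1_{R_1}(z)\,\mathrm{clip}(\hat v^\top\tilde z)$.

---

*Proposition 2 (**Properties of descent trimming**):* Algorithm 2 uses $\tilde O(d\theta)$ bits. If $M(R_1)\preceq KI$, the following statements hold:

i) $\mathbb E_P[\mathbf 1_{R_2}\,t]\le1/(4\theta)$;

ii) $P(R_1\setminus R_2)\le18\,\mathrm{adv}(h)+\eta$.

**Proof.** See Appendix A.3.

### C. Trimming by caps

Proposition 2 controls the energy of the points with $t\le\theta$. The third procedure treats the larger margins. Let $J$ be the least nonnegative integer with $2^J\theta\ge\sqrt{Kd}$, so that $J\le\ell$. For each *level* $j=0,\dots,J-1$, put
$$\theta_j=2^j\theta,\qquad k_j=\Big\lceil\frac{\ell^2Kd}{\theta_j^2}\Big\rceil,\qquad\mu_j=\frac1{16\ell\theta_j^2}.$$
Let $\mathcal C_j$ be the set of vectors in $[-d,d]^{k_j}$ whose coordinates are multiples of $2^{-2\ell}$.

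---

**Algorithm 3:** Cap Trimming

**Input:** $R_2$. **Output:** $R_3$ and a test $h'$.

Set $R'=R_2$. For $j=0,\dots,J-1$, do the following.

1. A announces independent uniform sign vectors $\xi_1,\dots,\xi_{k_j}$. The *sketch* $\pi_j(z)$ consists of the numbers $\hat\xi_i^\top\tilde z$, rounded to multiples of $2^{-2\ell}$. The *caps* of level $j$ are the sets
$$H_c=\{z:c^\top\pi_j(z)\ge k_j\theta_j/2\},\qquad c\in\mathcal C_j .$$
2. B draws $N=\ell^6Kd$ independent points from $Q$ and sends the sketches of those in $R_2$. A cap is *clean* if it contains none of the points whose sketches were sent.
3. While some clean cap satisfies $P(H_c\cap R')\ge\mu_j$, A sends $c$, and $R'$ is replaced by $R'\setminus H_c$.

**Return** $R_3=R'$ and $h'=\mathbf 1_{R_2\setminus R_3}$.

---

*Proposition 3 (**Properties of cap trimming**):* Algorithm 3 uses $\tilde O(d+d^2/\theta^2)$ bits. Suppose that every data point $z\in R_2$ satisfies $\|\tilde z\|^2\le Kd$. With probability at least $1-2^{-4\ell}$, the following statements hold:

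i) $\mathbb E_P[\mathbf 1_{R_3}\mathbf 1_{\{t>\theta\}}\,t^2]\le1/4$;

ii) $P(R_2\setminus R_3)\le2\,\mathrm{adv}(h')$.

**Proof.** See Appendix A.4.

*Remark 1 (**Role of the levels**):* At level $j$ we must detect sets of mass about $\theta_j^{-2}$, which may be as small as about $1/d$. Such a set matters only if its margin is large, and then it is visible in dimension about $d/\theta_j^2$. The two effects cancel, so $\tilde O(d)$ sampled sketches suffice at every level. □

## V. The Weak Separation Algorithm

We now repeat the three procedures, recomputing the frame each time. Unless the region loses most of its mass, its energy cannot fall much below $\gamma^2$. Hence one of the tests produced along the way must have a noticeable advantage.

---

**Algorithm 4:** Weak Separation

**Input:** $P$ at node A and $Q$ at node B. **Output:** a public test.

1. Set $R=\mathbb R^d$.
2. Repeat the following *phase* $3\ell$ times. Node A computes the frame of $R$. The nodes run Algorithms 1, 2 and 3, record the tests $h,h'$, and replace $R$ by $R_3$.
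3. For each recorded test, A sends its $P$-mean and B sends its $Q$-mean, each to accuracy $\eta/8$.

**Return** the recorded test with the largest estimated advantage.

---

*Proposition 4 (**Properties of weak separation**):* Algorithm 4 uses $\tilde O(d\theta+d^2/\theta^2)$ bits. With probability at least $1-2^{-3\ell}$, it returns a test of advantage at least $\eta/2$.

**Proof.** The communication bound follows from Propositions 1–3. Their conclusions hold in all phases except with probability $6\ell\,2^{-4\ell}\le2^{-3\ell}$. Assume that they hold.

Since $t>0$ on $X$, in each phase
$$\mathbb E_P[\mathbf 1_{R_3}t^2]\le\theta\,\mathbb E_P[\mathbf 1_{R_2}t]+\mathbb E_P[\mathbf 1_{R_3}\mathbf 1_{\{t>\theta\}}t^2]\le\tfrac12 .$$
Equivalently, $E(R_3)\le(E(R)+\rho)/2$. The initial energy is at most $1$, so the final region $R_{\rm end}$ satisfies
$$\gamma^2P(R_{\rm end})\le E(R_{\rm end})\le2^{-3\ell}+\rho\le\gamma^2/8 .$$
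Thus the phases remove $P$-mass at least $7/8$.

Suppose that every recorded test has advantage less than $\eta$. Then each phase removes mass at most $\eta+19\eta+2\eta=22\eta$. The total is at most $66\ell\eta=0.22$, a contradiction. Some recorded test therefore has advantage at least $\eta$. Advantages are estimated within $\eta/4$, so the returned test has advantage at least $\eta/2$. □

*Remark 2 (**Local computation**):* Only the search over $\mathcal C_j$ in Algorithm 3 takes more than polynomially many operations. It can be done by enumerating $2^{\tilde O(d/\theta^2)}$ vectors. For $\theta=\sqrt{Kd}$ we have $J=0$, and the search disappears. □

## VI. From Weak Separation to Classification

We boost the weak learner on pairs of examples, as in [16]. The weights on pairs factor into a distribution on $X$ and one on $Y$, so each node updates its own weights.

*Proposition 5 (**Two-node separation**):* Suppose that A holds $X$, B holds $Y$, the two sets are $\gamma$-separated, and $|X|,|Y|\le m$. Using $\tilde O(d\theta+d^2/\theta^2)$ bits, the nodes find, with probability at least $1-2^{-\ell}$, a public set that contains $X$ and is disjoint from $Y$.

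**Proof.** If $X$ or $Y$ is empty, take $\emptyset$ or $\mathbb R^d$, respectively. Otherwise, let $\alpha=\eta/4$ and start with the public function $F=0$. In each round, run Algorithm 4 with
$$P(x)\propto e^{-F(x)},\qquad Q(y)\propto e^{F(y)},$$
and replace $F$ by $F+\alpha h$, where $h$ is the returned test. Consider
$$Z=\sum_{x\in X}\sum_{y\in Y}e^{F(y)-F(x)} .$$
By Hoeffding's lemma, a successful round multiplies $Z$ by
$$\mathbb E_Pe^{-\alpha h}\;\mathbb E_Qe^{\alpha h}\le\exp\big(-\alpha\,\mathrm{adv}(h)+\alpha^2\big)\le\exp(-\eta^2/16).$$
Perform $64\ell/\eta^2=O(\ell^3)$ rounds. All succeed with probability at least $1-2^{-\ell}$, and then $Z\le m^2e^{-4\ell}\le e^{-2}$. Hence $F(x)\ge F(y)+2$ for all $x\in X$ and $y\in Y$. Node A sends $b=\lfloor\min_XF\rfloor$, and the required set is $\{z:F(z)\ge b\}$. □

**Proof of Theorem 1.** For each ordered pair $(i,j)$, apply Proposition 5 to $X_i$ and $Y_j$, obtaining a set $S_{ij}$. When $i=j$, the node plays both roles and sends the transcript to the center. All runs succeed except with probability $n^22^{-\ell}\le\delta$. Put
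$$S=\bigcup_{i=1}^n\ \bigcap_{j=1}^nS_{ij}.$$
A point of $X_i$ belongs to $S_{ij}$ for every $j$, so it lies in $S$. A point of $Y_j$ belongs to no $S_{ij}$, so it lies outside $S$. Taking $\theta=d^{1/3}$ proves (i). Taking $\theta=\sqrt{Kd}$ and using Remark 2 proves (ii). □

## VII. Applications

### A. Distributed PAC learning

Suppose that node $i$ samples from an unknown distribution $D_i$ on the unit ball. A point $z$ is labeled positive when $w^\top z>0$, for an unknown unit vector $w$. The error of a classifier is measured under $D=\frac1n\sum_iD_i$.

*Corollary 1 (**PAC learning**):* Suppose that positive points satisfy $w^\top z\ge\gamma$ almost surely. With probability at least $1-\delta$, the center can obtain a classifier of error at most $\epsilon$ using
$$n^2d^{4/3}\,\mathrm{polylog}\frac{nd}{\gamma\epsilon\delta}$$
bits and polynomially many samples. With $d^{3/2}$ in place of $d^{4/3}$, the local computation is also polynomial.

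**Proof.** Each node draws $m$ examples, and the nodes apply Theorem 1 with confidence parameter $\delta/2$. If the protocol uses at most $B$ bits, it has at most $2^{B+1}$ possible outputs. Consider a fixed classifier whose errors $\epsilon_i$ under the $D_i$ have average greater than $\epsilon$. It is consistent with the sample with probability $\prod_i(1-\epsilon_i)^m\le e^{-\epsilon nm}$.

As in [17], it is therefore enough that $\epsilon nm\ge B+1+\ln(2/\delta)$. Since $B$ grows only polylogarithmically with $m$, a polynomial value of $m$ satisfies this condition. □

### B. Non-concentrated distributions

Let $d\ge3$, and suppose that $D$ has density at most a constant $c\ge1$ relative to the uniform measure on the sphere. No margin is assumed. Since $D\{0<w^\top z<\gamma\}\le c\gamma\sqrt d$, the sample is $\gamma$-separated with probability at least $1-\delta$ for $\gamma=\delta/(cnm\sqrt d)$. The proof of Corollary 1 then gives a protocol with $n^2d^{4/3}\,\mathrm{polylog}(nd/(\epsilon\delta))$ bits. For these distributions, [1] uses $O(n^2\sqrt{d\log(dn/\epsilon)}/\epsilon^2)$ vectors. Our bound improves the dependence on both $d$ and $\epsilon$.

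### C. Threshold functions

Consider a threshold function on $\{-1,1\}^d$ whose weights and threshold are integers of magnitude at most $W$. The map $z\mapsto(z,1)/\sqrt{d+1}$ makes its two classes $\gamma$-separated with $\gamma=1/((d+1)W)$. For a fixed number of nodes and $W\le2^{\mathrm{polylog}\,d}$, these functions can thus be learned under every distribution with $d^{4/3}\,\mathrm{polylog}(d/(\epsilon\delta))$ bits.

## VIII. Conclusion

We showed that a fixed number of nodes can learn halfspaces under arbitrary distributions with $\tilde O(d^{4/3})$ bits. Quadratic communication is therefore unnecessary for every inverse polynomial margin, and even for inverse quasi-polynomial margins. This remains true, with exponent $3/2$, when local computation must be polynomial.

We have not determined the optimal exponent, which lies between $1$ and $4/3$. We also do not know whether $4/3$ can be attained with polynomial local computation, or whether the factor $n^2$ can be reduced to $n$.

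## Appendix

### A.1: Proof of Fact 3

Put $g=\nabla f(r)$. Smoothness gives $f(v^+)\le f(r)-\|g\|^2/(2\Lambda)$. Expand $\|s^+-u^*\|^2$, and use the convexity of the squared norm together with $\tau^2/\lambda=1/\Lambda$ and $\tau(s-r)=r-v$. This gives
$$\begin{aligned}\frac\lambda2\|s^+-u^*\|^2\le{}&(1-\tau)\frac\lambda2\|s-u^*\|^2+\tau\frac\lambda2\|r-u^*\|^2\\&+\tau g^\top(u^*-r)+(1-\tau)g^\top(v-r)+\frac{\|g\|^2}{2\Lambda}.\end{aligned}$$
Strong convexity gives $g^\top(u^*-r)\le f(u^*)-f(r)-\frac\lambda2\|r-u^*\|^2$, and convexity gives $g^\top(v-r)\le f(v)-f(r)$. Substituting these bounds and adding the bound on $f(v^+)$ proves the claim. □

### A.2: Proof of Proposition 1

There are at most $800\ell^3$ probes, and each transmits at most $2\ell+1$ vectors. This proves the communication bound.

For the first statement, note that each probe has $\|u\|\le1/2$, hence $\|\hat u\|\le1$. By (1) and Markov's inequality, it removes $P$-mass at most $a^{-2}$. The total is at most $800\ell^{-3}\le\eta$.

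We next analyze one sweep, conditionally on the preceding ones. Put $G=M^q$. We have $\|M\|\le\operatorname{tr}M\le16/\gamma^2\le2^{3\ell}$. One multiplication by $M$ turns an error $\Delta$ into an error of at most $\|M\|(\Delta+\kappa)+\kappa$. At the end of a probe, therefore,
$$\|g-G\xi\|\le2\ell\,2^{3\ell^2}\kappa\le2^{-2\ell}. \tag{4}$$
All transmitted vectors have norm at most $2^{4\ell^2}$, which is within the allowed range.

Suppose that $\|G\|_F\ge1$, and let $z$ be a data point with $\|G\tilde z\|\ge20a\|G\|_F$. By Fact 1(i), with probability at least $1/12$ we have $|\xi^\top G\tilde z|\ge14a\|G\|_F$. Since $\mathbb E\|G\xi\|^2=\|G\|_F^2$, we have $\|G\xi\|\le5\|G\|_F$ except with probability $1/25$. Both events hold with probability at least $1/24$. In that case (4) gives
$$|g^\top\tilde z|\ge13a\|G\|_F,\qquad\max\{\|g\|,1\}\le6\|G\|_F .$$
Hence $|\hat u^\top\tilde z|\ge13a/12-2^{\ell+2}\kappa>a$, and the probe removes $z$.

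Such a point survives the sweep with probability at most $(23/24)^{100\ell}\le2^{-6\ell}$. Take a union bound over the data points and the sweeps. Except with probability $2^{-4\ell}$, every sweep with $\|G\|_F\ge1$ leaves only data points that satisfy
$$\|G\tilde z\|^2\le400a^2\|G\|_F^2. \tag{5}$$
In the initial sweep $G=I$, so (5) proves the second statement.

For the third statement, put $p=2\ell$. Consider a later sweep that starts with $\|M\|>K$, so that $\|G\|_F\ge1$. Let $M'\preceq M$ be the matrix at its end. Fact 2 and (5) give
$$\operatorname{tr}(M'^{\,p+1})\le\operatorname{tr}(M^pM')\le400a^2\operatorname{tr}(M^p).$$
By Hölder's inequality and $d^{1/(p+1)}\le2$,
$$\operatorname{tr}(M^p)\le d^{1/(p+1)}\big(\operatorname{tr}M^{p+1}\big)^{p/(p+1)}\le\frac{2\operatorname{tr}(M^{p+1})}{\|M\|}.$$
Since $K=1600a^2$, the sweep at least halves $\operatorname{tr}(M^{p+1})$. This trace is initially at most $2^{3\ell(2\ell+1)}\le2^{7\ell^2}$.

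The matrices decrease in the semidefinite order. If $\|M(R_1)\|>K$, then all $7\ell^2$ later sweeps started with norm greater than $K$, and the final trace is at most $1$. This is a contradiction. □

### A.3: Proof of Proposition 2

Since $1/\tau=\tilde O(\theta)$, the algorithm transmits $\tilde O(\theta)$ vectors.

The derivative of $\phi$ is 1-Lipschitz. By (1) and $M(R_1)\preceq KI$, the gradient of $f$ is $\Lambda$-Lipschitz. The function $f$ is also $\lambda$-strongly convex. Its minimizer $u^*$ satisfies
$$\frac\lambda2\|u^*\|^2\le f(u^*)\le f(0)\le1. \tag{6}$$

We first account for rounding. Initially $V\le2$. Consider a step that starts with $V\le3$. The gradient used by A has error at most $(K+1)\kappa$. Each new iterate is therefore within $(K+1)\kappa/\lambda\le2^{2\ell}\kappa$ of the exact update (2).

By Fact 3 and strong convexity, both exact updates lie within $\sqrt{6/\lambda}\le2^\ell$ of $u^*$. On the ball of radius $2^\ell+1$ around $u^*$, the function $V$ is $2^{2\ell}$-Lipschitz in each argument. Thus
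$$V_{\rm new}\le(1-\tau)V+2^{5\ell}\kappa .$$
Since $1/\tau\le2^\ell$, induction shows that after $i$ steps
$$V\le2(1-\tau)^i+2^{6\ell}\kappa\le3 .$$
In particular, all transmitted vectors are within the allowed range. At the end $V\le2^{-10\ell}$, so $\|v-u^*\|^2\le2V/\lambda\le2^{-8\ell}$. Every data point consequently satisfies
$$|(\hat v-u^*)^\top\tilde z|\le(2^{-4\ell}+\kappa)2^{\ell+2}\le\eta/36\le1/6. \tag{7}$$

We now prove the first statement. The equation $\nabla f(u^*)=0$ reads
$$\mathbb E_P[\mathbf 1_{R_1}(1-u^{*\top}\tilde x)_+\,\tilde x]-\mathbb E_Q[\mathbf 1_{R_1}(1+u^{*\top}\tilde y)_+\,\tilde y]=\lambda u^* .$$
Take the inner product with the unit vector $e$ of (1). Since $t\le0$ on $Y$, (6) gives
$$\mathbb E_P[\mathbf 1_{R_1}(1-u^{*\top}\tilde x)_+\,t(x)]\le\lambda\|u^*\|\le\sqrt{2\lambda}=\frac1{12\theta}.$$
The integrand is nonnegative. By (7), the factor $(1-u^{*\top}\tilde x)_+$ is at least $1/3$ on $X\cap R_2$. The first statement follows.

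For the second statement, observe that
$$\phi(0)-\phi(s)\le\mathrm{clip}(s)-\tfrac12\mathrm{clip}(s)^2\qquad\text{for all }s\in\mathbb R .$$
Equality holds for $s\ge-1$. For $s<-1$, the left side is $s-s^2/2$, which is less than $-3/2$.

Let $h^*(z)=\mathbf 1_{R_1}(z)\,\mathrm{clip}(u^{*\top}\tilde z)$. Applying the inequality to both expectations in (3), we obtain
$$0\le f(0)-f(u^*)\le\mathrm{adv}(h^*)-\tfrac12\mathbb E_P[(h^*)^2].$$
By (7), $h^*\ge1/3$ on $X\cap(R_1\setminus R_2)$, and $\mathrm{adv}(h^*)\le\mathrm{adv}(h)+\eta/18$. Hence
$$P(R_1\setminus R_2)\le18\,\mathrm{adv}(h^*)\le18\,\mathrm{adv}(h)+\eta .\qquad\square$$

### A.4: Proof of Proposition 3

At every level $\theta_j^2<Kd$, so
$$k_j\le2\ell^2Kd/\theta_j^2,\qquad|\mathcal C_j|\le2^{4\ell k_j}. \tag{8}$$
The announced vectors and the sampled sketches cost $\tilde O(dk_j)$ bits at level $j$. These costs sum to $\tilde O(d^2/\theta^2)$. At most $1/\mu_j$ caps are removed at level $j$, and naming them costs $O(\ell k_j/\mu_j)=\tilde O(d)$ bits.

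We establish two events at each level. First, apply Fact 1(ii) with $b=\sqrt{Kd}$ and $s=\theta_j/4$. Except with probability $4m\exp(-c_0\ell^2/16)$, every data point $z\in R_2$ satisfies
$$\Big|\frac1{k_j}\sum_i(\xi_i^\top e)(\xi_i^\top\tilde z)-t(z)\Big|<\frac{\theta_j}4 .$$
Let $c^*\in\mathcal C_j$ be the rounding of $(\xi_i^\top e)_i$. We have $|\xi_i^\top e|\le\sqrt d$ and $|\xi_i^\top\tilde z|\le d\sqrt K$. Passing to $c^*$ and $\pi_j(z)$ changes each factor by at most $2^{1-2\ell}$. It therefore changes each product by at most $1/4\le\theta_j/4$, and
$$\big|c^{*\top}\pi_j(z)/k_j-t(z)\big|<\theta_j/2. \tag{9}$$

Second, condition on the announced vectors. The sample of B is independent of them. By (8), a fixed cap with $Q(H_c\cap R_2)>\mu_j/2$ is clean with probability at most
$$\exp(-N\mu_j/2)=\exp\Big(-\frac{\ell^5Kd}{32\theta_j^2}\Big)\le\exp(-\ell^3k_j/64).$$
A union bound over $\mathcal C_j$ shows that, except with probability $2^{-5\ell}$,
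$$Q(H_c\cap R_2)\le\mu_j/2\quad\text{for every clean cap of level }j. \tag{10}$$
Both (9) and (10) hold at all levels with probability at least $1-2^{-4\ell}$. Assume that they do.

By (9), the cap $H_{c^*}$ contains no point of $Y\cap R_2$, so it is clean. It also contains every point of $X\cap R_2$ with $t>\theta_j$. The stopping condition of the loop therefore gives
$$P(R_3\cap\{t>\theta_j\})<\mu_j .$$
Every data point in $R_2$ has $t\le\sqrt{Kd}\le2^J\theta$. Summing over the intervals $(\theta_j,2\theta_j]$, we obtain
$$\mathbb E_P[\mathbf 1_{R_3}\mathbf 1_{\{t>\theta\}}t^2]\le\sum_{j<J}4\theta_j^2\mu_j=\frac J{4\ell}\le\frac14 .$$
This is the first statement.

Finally, each cap removed at level $j$ takes new $P$-mass at least $\mu_j$. By (10), it takes $Q$-mass at most $\mu_j/2$. Hence $Q(R_2\setminus R_3)\le\frac12P(R_2\setminus R_3)$, which is the second statement. □
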